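\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\nn}{\mathbf n}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Flat free boundaries in the Neumann Bernoulli problem]{Regularity and Irregularity of Flat Free Boundaries in the Neumann Bernoulli Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Neumann Bernoulli problem asks for a harmonic function with zero normal derivative and unit gradient on a free boundary. In dimension $n\ge3$ it is not elliptic, and Li, Lin, Weiss and Xie recently pointed out that no theorem of the type {\em flatness implies regularity} is known for it. We show that the validity of such a theorem is decided by the sign of the curvature of the streamlines.

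If the streamlines of a smooth solution bend into the fluid, then every energy minimizing weak solution uniformly close to it has a $C^\infty$ free boundary. No regularity of the flow region is assumed, and microstructure is allowed a priori. In particular, a free boundary trapped near a uniformly convex graph is smooth. If the streamlines bend into the cavity, as they do on the Levinson cavity, the statement is false: for every $k$, every smooth solution is locally a $C^k$ limit of solutions whose free boundaries are not smooth. As an application of the regularity theorem we construct smooth free boundaries around every knot.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The thin layer Newton approach}

The regularity theory of a free boundary problem usually starts from a theorem saying that a weak solution close to a known smooth one is itself smooth. For the Dirichlet Bernoulli problem this is due to Alt and Caffarelli \cite{AC}, Caffarelli \cite{Caf} and De Silva \cite{DS}. Their proofs zoom in at a point and improve the flatness by a fixed factor at each scale. They rely on a scale invariant model solution with an elliptic linearization. The problem studied here has no such model.

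Instead of shrinking a ball around a point, we shrink a layer around the whole free boundary. Suppose that a weak solution lies within $\eps$ of a smooth approximate solution.
\begin{enumerate}[label=\arabic*.]
\item Outside a layer whose thickness is a small power of $\eps$, the fluid and the cavity are identified, and the potential is harmonic in the fluid.
\item The linearized problem is solved in the layer, {\em with the unknown weak solution itself as Dirichlet datum} on the fluid side.
\item The corrected function solves the nonlinear problem up to an error of almost $\eps^2$.
\item A comparison argument shows that it is also that close to the weak solution, because the influence of the sides of a thin layer decays exponentially.
\end{enumerate}
The procedure is then repeated in a much thinner layer. As in Moser's iteration \cite{Mos}, any fixed loss of derivatives is harmless. The result is $C^\infty$ regularity in one stroke, with no Harnack inequality at the free boundary and no hodograph transform.

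\subsection{The Neumann Bernoulli problem}

A steady irrotational flow of an ideal fluid in $D\subset\R^n$, bounded by a surface $\Gamma$ of constant pressure, has a potential $\phi$ with
\begin{equation}\label{eq:NB}
\Delta\phi=0\ \text{ in }D,\qquad \partial_\nu\phi=0\ \text{ and }\ |\nabla\phi|=1\ \text{ on }\Gamma .
\end{equation}
Here $\nu$ is the unit normal pointing {\em into} $D$. For $n=3$ this is the equation of jets and cavities \cite{Lev,GLS}. It also describes a vacuum magnetic field next to a field-free plasma \cite{BFKK}, and an optimal conductor \cite{KS}. For any function $\phi$ we write
\[
W_\phi:=\tfrac12(|\nabla\phi|^2-1),\qquad E_\phi:=\nabla\phi\cdot\nabla W_\phi .
\]
For a $C^2$ solution, differentiation of the boundary conditions gives
\begin{equation}\label{eq:kappa}
\nabla W_\phi=\kappa\nu\quad\text{on }\Gamma,\qquad \kappa=\mathrm{II}(\nabla\phi,\nabla\phi),
\end{equation}
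where $\mathrm{II}$ is the second fundamental form with respect to $\nu$. Thus $\kappa$ is the curvature of the streamline, and it is positive when the streamline bends into the fluid. If the flow has direction $e_1$, the linearized boundary condition has the symbol
\begin{equation}\label{eq:symbol}
\xi_1^2+\kappa|\xi|,\qquad \xi\in\R^{n-1},
\end{equation}
which is not elliptic for $n\ge3$.

In the plane, and for axially symmetric flows, a stream function turns \eqref{eq:NB} into a Dirichlet Bernoulli problem. Li, Lin, Weiss and Xie \cite{LLWX} proved Levinson's growth law for axially symmetric cavities. They emphasize that no flatness-implies-regularity theorem is available for \eqref{eq:NB}, and they name such a theorem as an aim of their program.

The closest earlier result known to us is due to Alazard and M\'etivier \cite[Section 7.1]{AM}. For three-dimensional steady waves they observed that the problem is hypoelliptic where the Taylor sign is reversed, which means $\kappa>0$ here, and they showed that $C^2$ solutions are smooth near such points. For the other sign they proved smoothness of doubly periodic waves under a Diophantine condition. Related results hold with surface tension \cite{CM} and for the planar Rayleigh--Taylor problem \cite{KL}. All of these start from a classical solution. For the weak solutions considered below it is known that $(W_\phi)_+$ is continuous \cite{SV,CF}, but this says nothing about the shape of the free boundary.

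\subsection{Main results}

A {\em weak solution} in an open set $U$ is a pair $\phi\in H^1(U)$, $\theta\in L^\infty(U;[0,1])$ such that
\begin{equation}\label{eq:weak}
\dv(\theta\nabla\phi)=0,\qquad \theta=1\ \text{ a.e.\ in }\{|\nabla\phi|>1\},\qquad \theta=0\ \text{ a.e.\ in }\{|\nabla\phi|<1\}.
\end{equation}
This is the Euler--Lagrange system of the convex functional $\int(W_\phi)_+$. It is dual to the relaxation \cite{KS} of the problem of minimizing
\[
\int|u|^2+|\{u\ne0\}|\qquad\text{among fields with }\dv u=0,
\]
which is the analogue for \eqref{eq:NB} of the Alt--Caffarelli functional. The flow region is $\{\theta>0\}$. It is merely a measurable set, and the values $0<\theta<1$ describe fine mixtures of fluid and cavity. A classical solution with $\kappa>0$, extended across $\Gamma$, is locally a weak solution with $\theta=\one_D$.

Let $\sigma\in\{1,-1\}$. We call $\psi\in C^2(\R^n)$ a {\em solution of sign $\sigma$} in $B_\rho$ if $W_\psi(0)=0$, $\nabla W_\psi(0)\neq0$, and
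\[
\Delta\psi=0\ \text{ in }B_\rho\cap\{\sigma W_\psi>0\},\qquad E_\psi=0\ \text{ on }B_\rho\cap\{W_\psi=0\}.
\]
Near the origin these are exactly the extensions of solutions of \eqref{eq:NB} with $0\in\Gamma$ and $\sigma\kappa(0)>0$. An example is the angle function $\vartheta$ around an axis, with $\Gamma$ the unit cylinder. It has sign $1$ if the fluid is inside, and sign $-1$ if the fluid is outside.

\begin{theorem}\label{thm:reg}
Let $n\ge2$. There are $N=N(n)$ and $A=A(n)$, and for each $\Lambda\ge1$ there is $\rho_0>0$, such that the following holds for $0<\rho\le\rho_0$. Let $\psi$ be a solution of sign $1$ in $B_\rho$ with $\|\psi\|_{C^N}\le\Lambda$ and $|\nabla W_\psi(0)|\ge1/\Lambda$. Let $(\phi,\theta)$ be a weak solution in $B_\rho$ with
\begin{equation}\label{eq:flat}
|\phi-\psi|\le\rho^A\qquad\text{a.e.\ in }\{\theta>0\}\cup\{W_\psi>0\}.
\end{equation}
Then in $B_{\rho/2}$ one has $\theta=\one_D$ for an open set $D$ with $C^\infty$ boundary $\Gamma$. The function $\phi$ is smooth up to $\Gamma$ and solves \eqref{eq:NB}, with $\kappa>0$ on $\Gamma$ and $|\nabla\phi|>1$ in $D$. More precisely, $D=\{W_{\psi_\infty}>0\}$, where
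\[
\|\psi_\infty-\psi\|_{C^4}\le\rho^2,\qquad \|\psi_\infty\|_{C^m}\le C(m,n,\Lambda,\rho)\quad\text{for all }m .
\]
\end{theorem}

Near a convex surface it is enough to know the position of the free boundary. Let $Q_\rho:=B'_\rho\times(-\rho,\rho)$, where $B'_\rho$ is the ball in $\R^{n-1}$.

\begin{theorem}\label{thm:geo}
Let $g\in C^\infty(\overline{B_1'})$ satisfy $|g|\le1/4$ and $D^2g>0$, and let $M>0$. There is $\eps>0$ with the following property. If $(\phi,\theta)$ is a weak solution in $Q_1$ with $\|\nabla\phi\|_{L^2}\le M$ and
\[
\theta=1\ \text{ a.e.\ in }\{x_n>g+\eps\},\qquad \theta=0\ \text{ a.e.\ in }\{x_n<g-\eps\},
\]
then in $Q_{1/2}$ it is a classical solution with $\theta=\one_{\{x_n>h\}}$, and $\|h\|_{C^m(B'_{1/2})}\le C(m,g,M)$ for all $m$.
\end{theorem}

For the opposite sign, regularity fails even among classical solutions. Below, $(x_1,\varrho,\vartheta)$ are cylindrical coordinates in $\R^3$.

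\begin{theorem}\label{thm:irr}
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Let $n\ge3$, and let $\psi\in C_c^\infty(\R^n)$ be a solution of sign $-1$ in some ball. For every $k\ge2$ there are $\rho>0$ and $k'\in\mathbb N$ with the following property. For every $\eps>0$ there is $\phi$ with $\|\phi-\psi\|_{C^k}\le\eps$ which solves \eqref{eq:NB} in $B_\rho$, with $D=\{W_\phi<0\}$, and whose free boundary is not of class $C^{k'}$ in $B_\rho$.
\item There are $c,C>0$ and, for all small $\lambda>0$, classical solutions $\phi_\lambda$ of \eqref{eq:NB} in domains $\{\varrho>1+\lambda\eta_\lambda(x_1/\lambda)\}\subset\R^3$, with $\eta_\lambda$ of period $2\pi$, such that
\[
|\nabla\phi_\lambda-\nabla\vartheta|\le C\sqrt\lambda,\quad |\nabla\phi_\lambda|\le1,\quad \kappa\le-\tfrac12,\quad |\eta_\lambda|\le1,\quad \max|\eta_\lambda'|\ge c .
\]
Like $\vartheta$, the potentials $\phi_\lambda$ are defined locally. In particular, flatness gives no modulus of continuity for the normal.
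\end{enumerate}
\end{theorem}

We add some remarks on the scope of these statements.

\begin{remark}
The value $\kappa=0$ must be excluded from Theorem \ref{thm:reg} when $n\ge3$. Indeed, $\phi=x_1$ and $\theta=\one_{\R\times D'}$ form a weak solution for every measurable $D'\subset\R^{n-1}$. So closeness to a plane implies nothing, even for minimizers, and flatness has to be measured against a curved solution.
\end{remark}

\begin{remark}
The cavities of \cite{LLWX} satisfy $|\nabla\phi|\le1$, hence $\kappa<0$ by Hopf's lemma. Theorem \ref{thm:irr}\textup{(i)} therefore applies at every point of the free boundary of the Levinson cavity. Its smoothness does not persist under local perturbations without axial symmetry. We do not claim that the perturbed flows extend to global cavity flows.
\end{remark}

\begin{remark}
The proof gives $A=40n+320$, which is far from optimal. We do not prove a version of Theorem \ref{thm:reg} that is invariant under the parabolic scaling of \eqref{eq:symbol}, nor a bound on the set of free boundary points where \eqref{eq:flat} fails. The theorem concerns the minimizing class \eqref{eq:weak}, not arbitrary critical points.
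\end{remark}

Weak solutions exist by convexity, so Theorem \ref{thm:reg} produces classical solutions without symmetry.

\begin{theorem}\label{thm:knot}
Let $\mathcal C\subset\R^3$ be a smooth simple closed curve, and let $\varrho$ be the distance from $\mathcal C$. For every sufficiently small $\delta>0$ there is a smooth torus $\Gamma$, which is a normal graph of height $o(\delta)$ over $\{\varrho=\delta\}$, with the following property. On the closure of the region $D$ between $\{\varrho=\delta/2\}$ and $\Gamma$ there is a smooth field $u$, tangent to $\partial D$ and with circulation $2\pi\delta$ around $\mathcal C$, such that
\[
\dv u=0,\quad \operatorname{curl}u=0,\quad |u|>1\ \text{ in }D,\qquad |u|=1\ \text{ on }\Gamma .
\]
\end{theorem}

This is the magnetic cavity which a current-carrying wire of arbitrary shape opens in a field-free plasma. Knotted magnetohydrodynamic equilibria of other kinds are constructed in \cite{ELP,EPP}. Here the wire is prescribed, and no small value of $\delta$ has to be excluded.

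\subsection{Key ideas of the proof and the structure of the paper}

Section \ref{sec:pre} contains a comparison principle for weak solutions. The potential is not unique in the cavity, so comparison controls it only in the fluid. We use this freedom to redefine it in the cavity at each step of the iteration. We also identify the phases away from the free boundary. For this we use Savin's theorem \cite{Sav}, as Colombo and Figalli \cite{CF} do.

In Section \ref{sec:lin} we linearize at an approximate solution, for both signs at once. The free boundary is the level set $\{W_\psi=0\}$, so the only unknown is the function $\psi$. The linearized boundary operator is of second order along the streamlines and of first order across the boundary.

For $\sigma=1$ this operator is coercive and admits barriers. In Section \ref{sec:reg} we carry out the four steps described above and prove Theorems \ref{thm:reg} and \ref{thm:geo}.

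For $\sigma=-1$ the symbol \eqref{eq:symbol} has real zeros. In Section \ref{sec:irr} we solve the linear problem by a weighted energy estimate of hyperbolic type. We then run Newton's method and insert at each step a wave, built by geometric optics, which the later corrections are too small to remove. This proves Theorem \ref{thm:irr}(i). Part (ii) is a bifurcation argument. Theorem \ref{thm:knot} is proved in Section \ref{sec:knot}.

\subsection{Notations}
Balls without a specified center are centered at the origin. Norms $C^m$ without a specified domain are taken over $\R^n$. We write $v_\pm=\max\{\pm v,0\}$. The constants $C$ and $c$ are positive and may change at each occurrence. In an estimate for derivatives of order $m$ they may depend on $m$.

\section{Preliminaries}\label{sec:pre}

\subsection{Comparison of weak solutions}

A weak solution satisfies $\Delta\phi=\dv((1-\theta)\nabla\phi)$ with $|(1-\theta)\nabla\phi|\le1$. By the Calder\'on--Zygmund estimate it is continuous, and
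\begin{equation}\label{eq:holder}
[\phi]_{C^{1/2}(U')}\le C(U',U)\bigl(1+\|\nabla\phi\|_{L^2(U)}\bigr)\qquad\text{for }U'\Subset U .
\end{equation}
We call $\phi'$ {\em equivalent} to $\phi$ if $(\phi',\theta)$ is a weak solution and $\phi'=\phi$ a.e.\ in $\{\theta>0\}$. We shall use the algebraic identity
\begin{equation}\label{eq:mono}
(\theta u-\theta'u')\cdot(u-u')=\frac{\theta+\theta'}2|u-u'|^2+(\theta-\theta')\frac{|u|^2-|u'|^2}2 .
\end{equation}
Its last term is nonnegative if both $(u,\theta)$ and $(u',\theta')$ obey the pointwise constraints in \eqref{eq:weak}.

\begin{lemma}\label{lem:comp}
Let $(\phi,\theta)$ be a weak solution in $U$, and let $\Omega\Subset U$ be open. Let $\chi$ be of class $C^3$ near $\overline\Omega$. Assume that $\phi<\chi$ on $\partial\Omega$ and that, in $\Omega$,
\[
\Delta\chi<0\ \text{ on }\{W_\chi\ge0\},\qquad \nabla W_\chi\ne0\ \text{ and }\ E_\chi\le0\ \text{ on }\{W_\chi=0\}.
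\]
Then $W_\chi<0$ in $G:=\Omega\cap\{\phi>\chi\}$, and $\theta=0$ a.e.\ in $G$. Consequently, replacing $\phi$ by $\min\{\phi,\chi\}$ in $\Omega$ gives an equivalent potential.
\end{lemma}

\begin{proof}
The function $\eta=(\phi-\chi)_+$ has compact support in $\Omega$. Put $\theta'=\one_{\{W_\chi>0\}}$. Integration by parts gives
\[
\int\theta'\nabla\chi\cdot\nabla\eta=-\int\theta'\eta\,\Delta\chi-\int_{\{W_\chi=0\}}\frac{\eta E_\chi}{|\nabla W_\chi|}\ge\int\theta'\eta\,|\Delta\chi| .
\]
Subtracting this from $\int\theta\nabla\phi\cdot\nabla\eta=0$ and using \eqref{eq:mono}, we get
\[
\int_G\Bigl(\frac{\theta+\theta'}2|\nabla\phi-\nabla\chi|^2+(\theta-\theta')(W_\phi-W_\chi)+\theta'\eta|\Delta\chi|\Bigr)\le0 .
\]
All three terms are nonnegative, so they vanish. By the third, the open set $G$ does not meet $\{W_\chi>0\}$. Since $\nabla W_\chi\neq0$ on $\{W_\chi=0\}$, it follows that $W_\chi<0$ in $G$. The second term is then $\theta(W_\phi-W_\chi)$, which is positive wherever $\theta>0$.
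\end{proof}

Applying the lemma to $-\phi$ gives the corresponding statement for lower barriers.

\subsection{Identification of the phases}

We use the following special case of Savin's small perturbation theorem \cite{Sav}. It is the case of the equation $\omega(\nabla v)\Delta v=0$, where $\omega\ge0$ is a cut-off function supported in $B_1$ and equal to $1$ near the origin.

\begin{lemma}[Savin]\label{lem:savin}
There is $c_1(n)>0$ with the following property. Let $v\in C(B_1)$ and $|v|\le c_1$. Suppose that $\Delta v=0$ in the viscosity sense for all test functions whose gradient at the contact point has length less than $1$. Then $v$ is of class $C^2$ near the origin, and $|\nabla v(0)|\le1/2$.
\end{lemma}

\begin{lemma}\label{lem:phase}
Let $(\phi,\theta)$ be a weak solution in $B_{\delta^2}(x)$. Suppose that $\|\psi\|_{C^2}\le\Lambda$ and $|\phi-\psi|\le\delta^4$ in this ball, where $\delta>0$ is small depending on $n$ and $\Lambda$.
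\begin{enumerate}[label=\textup{(\alph*)}]
\item If $W_\psi(x)\ge\delta$, then near $x$ one has $\theta=1$, $|\nabla\phi|>1$ and $\Delta\phi=0$.
\item If $W_\psi(x)\le-\delta$, then $\theta=0$ near $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose that a smooth $\chi$ touches $\phi$ from above at $x_1$, with $|\nabla\chi(x_1)|>1$. Then $\Delta\chi(x_1)\ge0$. Otherwise $\chi+|\cdot-x_1|^4-c$, with $c>0$ small, would contradict Lemma \ref{lem:comp} in a small ball. The same holds from below, with the opposite inequality.

Let $l$ be the first order Taylor polynomial of $\psi$ at $x$, so that $|\nabla l|\ge1+\delta/2$. The function $v(y)=2\delta^{-3}(\phi-l)(x+\delta^2y)$ satisfies $|v|\le C\delta$ and the other hypothesis of Lemma \ref{lem:savin}. Hence $\phi$ is $C^2$ near $x$ and $|\nabla\phi(x)|>1$. Now \eqref{eq:weak} gives the claim.

(b) In the ball one has $|\nabla\psi|\le1-\delta/2$. The function
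\[
\eta=\Bigl(\phi-\psi+2\delta^4-\frac\delta4|\cdot-x|\Bigr)_+
\]
has compact support and is positive near $x$. Since $|\nabla\phi|\ge1$ where $\theta>0$, we have $0=\int\theta\nabla\phi\cdot\nabla\eta\ge\frac\delta4\int_{\{\eta>0\}}\theta$.
\end{proof}

\section{Linearization at an approximate solution}\label{sec:lin}

\subsection{Approximate solutions and smoothing}

Fix an integer $k\ge4$ and a solution $\psi_*$ of sign $\sigma$ in some ball, with $\|\psi_*\|_{C^k}\le\Lambda$ and $|\nabla W_{\psi_*}(0)|\ge1/\Lambda$. After a rotation, $\nabla\psi_*(0)=e_1$ and $\sigma\nabla W_{\psi_*}(0)$ is a positive multiple of $e_n$. Let $K_0:=5n+40$. For an integer $K\ge\max\{K_0,4k\}$ and small $r>0$ put
\begin{equation}\label{eq:par}
\eps=r^K,\quad s=r^{5/4},\quad r'=r^{3/2},\quad \lambda=s^{1/8},\quad \beta=\eps s^{-n-6},\quad N_K=4K+12 .
\end{equation}
Here $\eps$ is the current error and $s$ is the smoothing scale. The number $r'$ will replace $r$, and $\lambda$ measures the loss of radius. From $K\ge K_0$ one gets
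\begin{equation}\label{eq:arith}
\beta\le r^{3K/4},\qquad \beta^2\le r^3(r')^{K+1},\qquad \eps s^{-m-n-1}\le r^{7K/16}\quad\text{for }m\le K/4 .
\end{equation}
In Sections \ref{sec:lin}--\ref{sec:irr}, constants may depend on $n,\Lambda,k,K$, and $r$ is small depending on these.

Let $4\lambda\le R\le\rho_1$. The small numbers $\rho_1$ and $\tau$ depend only on $n$ and $\Lambda$ and are fixed below. We call $\psi$ a {\em $(K,r)$-approximate solution} in $B_R$ if
\begin{enumerate}[label=(A\arabic*)]
\item $\|\psi-\psi_*\|_{C^k}\le\tau$;
\item $\|\psi\|_{C^{N_K}}\le r^{-N_K}$;
\item $|\Delta\psi|\le\eps$ in $S\cap\{\sigma W_\psi\ge0\}$, and $|E_\psi|\le\eps$ on $S\cap\{W_\psi=0\}$.
\end{enumerate}
Here $S:=B_R\cap\{|W_\psi|<r\}$ if $\sigma=1$, and $S:=B_R$ if $\sigma=-1$.

Let $\tilde\psi$ be the mollification of such a $\psi$ at scale $s$, by a real Schwartz kernel whose Fourier transform equals $1$ near the origin. Since $(s/r)^{N_K}=\eps r^3\le\eps s^2$, the standard smoothing estimates give
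\begin{equation}\label{eq:smooth}
\|\tilde\psi-\psi\|_{C^m}\le C\eps s^{2-m}\quad(m\le N_K),\qquad \|\tilde\psi\|_{C^m}\le C(1+s^{k-m})\quad(\text{all }m).
\end{equation}
In particular $\|\tilde\psi-\psi_*\|_{C^k}\le2\tau$. Near the origin we write
\[
u=\nabla\tilde\psi,\quad W=W_{\tilde\psi},\quad E=E_{\tilde\psi},\quad \nn=\frac{\nabla W}{|\nabla W|^2},\quad X=u-E\nn .
\]
The field $X$ is close to $e_1$ and satisfies $X\cdot\nabla W=0$. The linearized boundary operator will be
\[
\cB\zeta:=\dv\bigl((X\cdot\nabla\zeta)X\bigr)+\nabla W\cdot\nabla\zeta .
\]

\subsection{The linear problem}

We straighten $X$. For $y\in\R^{n-2}$ let $\Theta(0,y,z)$ be the point $(0,y,x_n)$ near the origin at which $\sigma W=z$, and let $\partial_t\Theta=X(\Theta)$. Then $\sigma W(\Theta)=z$, and the approximate flow region is $\{z>0\}$. We fix $\rho_2<1$, then $\rho_1$, and then $\tau$, so that $\Theta$ is a diffeomorphism on $(-\rho_2,\rho_2)^n$, $\sigma\partial_nW\ge c$ on its image, and the image of $(-\rho_2/2,\rho_2/2)^n$ contains $B_{2\rho_1}$. By \eqref{eq:smooth}, the chain rule and Gronwall's inequality,
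\[
|D^m\Theta|+|D^m\Theta^{-1}|\le C(1+s^{k-2-m}).
\]
From now on we identify functions with their pullbacks by $\Theta$. Put $J=|\det D\Theta|$ and $a=J(D\Theta)^{-1}(D\Theta)^{-T}$. Then
\[
J\Delta\zeta=\dv(a\nabla\zeta),\qquad J\cB\zeta=\partial_t(J\zeta_t)+\sigma e_n\cdot a\nabla\zeta,
\]
where the right-hand sides are computed in the variables $(t,y,z)$. Using a fixed cut-off function, we deform $a$ and $J$ to $I$ and $1$ outside the half cube, and extend them $2\pi$-periodically in $x'=(t,y)$. The matrix $a$ is symmetric, $a\ge cI$, $J\ge c$, and
\begin{equation}\label{eq:coef}
|D^ma|+|D^mJ|\le C(1+s^{k-3-m}).
\end{equation}

Let $f$ and $g$ be the products of $-J\Delta\tilde\psi$ and $-JE$ with a cut-off function of scale $\lambda$, equal to $1$ in $B_{R-\lambda}$ and supported in $B_{R-\lambda/2}$. Newton's method leads to
\begin{equation}\label{eq:lin}
\dv(a\nabla\zeta)=f\ \text{ in }\{0<z<d\},\qquad \partial_t(J\zeta_t)+\sigma e_n\cdot a\nabla\zeta=g\ \text{ on }\{z=0\}.
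\end{equation}
If $\sigma=1$ we take $d=s$. If $\sigma=-1$, then $d\in(s,\rho_2/2)$ will be a constant.

\begin{lemma}\label{lem:data}
For all $m$ one has $|D^mf|\le C\eps s^{-m-1}$ in $\{0\le z\le d\}$ and $|D^m_{x'}g|\le C\eps s^{-m-1}$ on $\{z=0\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:smooth}, $\|\tilde\psi-\psi\|_{C^2}\le C\eps$. So every point of $B_{R-\lambda/2}\cap\{0\le z\le d\}$ is within $C\eps$ of $S\cap\{\sigma W_\psi\ge0\}$, and likewise for the zero sets. The functions $\Delta\psi$ and $E_\psi$ are uniformly Lipschitz. Hence (A3) gives $|f|,|g|\le C\eps$ on the respective sets. Their derivatives of any order $m$ are bounded by $Cs^{-m}$. Interpolating between the orders $0$ and $mK$ on cubes of side $s$ gives the bound $C\eps^{1-1/K}s^{-m}$, and $\eps^{-1/K}=r^{-1}\le s^{-1}$.
\end{proof}

\subsection{The quadratic remainder}

\begin{lemma}\label{lem:quad}
Let $x\in\overline B_{R-2\lambda}$ and $\chi=\tilde\psi+\xi$, where $\|\xi\|_{C^3(B_{s^2}(x))}\le2\beta$. If $W_\chi(x)=0$, then there is a point $\bar x\in\{W=0\}$ with $|x-\bar x|\le C\beta$ and
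\[
E_\chi(x)=(E+\cB\xi)(\bar x)+O(\beta^2).
\]
\end{lemma}

\begin{proof}
We have
\[
W_\chi=W+u\cdot\nabla\xi+O(\beta^2),\qquad E_\chi=E+\nabla W\cdot\nabla\xi+(u\cdot\nabla)^2\xi+O(\beta^2).
\]
Let $\bar x$ be a point of $\{W=0\}$ nearest to $x$. By the first formula,
\[
x=\bar x-(u\cdot\nabla\xi)(\bar x)\,\nn(\bar x)+O(\beta^2).
\]
Since $E$ is bounded in $C^2$, the second formula gives
\begin{equation}\label{eq:taylor}
E_\chi(x)=\bigl[E-(\nn\cdot\nabla E)\,u\cdot\nabla\xi+\nabla W\cdot\nabla\xi+(u\cdot\nabla)^2\xi\bigr](\bar x)+O(\beta^2).
\end{equation}
By Lemma \ref{lem:data}, each of $E$, $X\cdot\nabla E$ and $\Delta\tilde\psi$ is $O(\beta)$ at $\bar x$. At this point, therefore,
\begin{gather*}
X=u+O(\beta),\qquad (X\cdot\nabla)^2\xi=(u\cdot\nabla)^2\xi+O(\beta^2),\\
\dv X=\Delta\tilde\psi-\nn\cdot\nabla E-E\dv\nn=-\nn\cdot\nabla E+O(\beta).
\end{gather*}
So the bracket in \eqref{eq:taylor} equals $E+\cB\xi+O(\beta^2)$.
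\end{proof}

For both signs we shall find a solution of \eqref{eq:lin} in the coordinate cube with
\begin{equation}\label{eq:zeta}
|D^m\zeta|\le C\eps s^{-m-n-1}\qquad\text{for }m\le N_K .
\end{equation}
We extend it across $z=0$ and $z=d$ by Seeley's operator \cite{See} at scale $s$, and cut it off near the boundary of the cube. The result is a function on $\R^n$, still denoted by $\zeta$, which satisfies \eqref{eq:zeta}. In particular $\|\zeta\|_{C^4}\le\beta$. In $B_{R-\lambda}$ it satisfies $E+\cB\zeta=0$ on $\{z=0\}$. The function $\Delta(\tilde\psi+\zeta)$ is bounded in $C^2$ and vanishes in $B_{R-\lambda}\cap\{0\le z\le d\}$. Taylor's formula then gives
\begin{equation}\label{eq:bulk}
|\Delta(\tilde\psi+\zeta)|\le C\beta^2\qquad\text{in }\overline B_{R-2\lambda}\cap\{-C\beta\le z\le d\}.
\end{equation}

\section{Regularity of flat free boundaries}\label{sec:reg}

In this section $\sigma=1$ and $k=4$, so that $z=W$ and $d=s$.

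\subsection{The linear problem in a thin layer}

\begin{lemma}\label{lem:lin+}
Let $h(x')$ be periodic, with $|D^mh|\le C\eps s^{-m-1}$ for all $m$. Then \eqref{eq:lin} has a smooth periodic solution with $\zeta=h$ on $\{z=s\}$, and the bound \eqref{eq:zeta} holds for all $m$.
\end{lemma}

\begin{proof}
Dilate all variables by $1/s$. The layer now has unit thickness, and all derivatives of $a$ and $J$ are bounded. Subtracting an extension of $h$ that vanishes near $z=0$, we may assume $h=0$. The problem then has the weak form
\[
\int a\nabla\zeta\cdot\nabla\eta+\frac1s\int_{z=0}J\zeta_t\eta_t=-\int\hat f\eta-\int_{z=0}\hat g\eta\qquad\text{for all }\eta\in\mathcal H .
\]
Here $\mathcal H$ consists of the periodic $H^1$ functions which vanish on $\{z=1\}$ and have finite norm
\[
\|\eta\|_{\mathcal H}^2=\int|\nabla\eta|^2+\frac1s\int_{z=0}\eta_t^2 .
\]
The period cell has volume $Cs^{1-n}$. So all Sobolev norms of the data $\hat f,\hat g$ are at most $C\eps s^{-n-1}$.

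The bilinear form is bounded and coercive on $\mathcal H$, uniformly in $s$, and the Lax--Milgram theorem gives a solution. The space $\mathcal H$ is invariant under translations in $x'$, and differentiating $a$ and $J$ produces forms which are bounded on $\mathcal H$. Difference quotients therefore give
\[
\|\partial_{x'}^\alpha\zeta\|_{\mathcal H}\le C\eps s^{-n-1}+C\sum_{|\alpha'|<|\alpha|}\|\partial_{x'}^{\alpha'}\zeta\|_{\mathcal H}.
\]
By induction all these norms are at most $C\eps s^{-n-1}$. The equation controls the derivatives in $z$. Sobolev's inequality and scaling back finish the proof.
\end{proof}

\subsection{Improvement of flatness}

We say that $(\phi,\psi)$ is {\em $(K,r)$-flat} in $B_R$ if $(\phi,\theta)$ is a weak solution in $B_R$, the function $\psi$ is a $(K,r)$-approximate solution there, and
\begin{enumerate}[label=(A\arabic*),start=4]
\item $|\phi-\psi|\le\eps$ in $S=B_R\cap\{|W_\psi|<r\}$.
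\end{enumerate}
In this situation Lemma \ref{lem:phase}, with $\delta=r^2$, shows that in $B_{R-r}$
\begin{equation}\label{eq:phases}
\begin{aligned}
&\theta=1,\ \ |\nabla\phi|>1,\ \ \Delta\phi=0&&\text{where } r^2\le W_\psi\le r/2,\\
&\theta=0&&\text{where } -r/2\le W_\psi\le-r^2 .
\end{aligned}
\end{equation}

\begin{proposition}\label{prop:step}
For each $K\ge K_0$ there is $\bar r(K)>0$, depending also on $n$ and $\Lambda$, with the following property. Let $(\phi,\psi)$ be $(K,r)$-flat in $B_R$, with $r\le\bar r(K)$. Then there are a potential $\phi'$ equivalent to $\phi$ and a function $\psi'\in C^\infty(\R^n)$ such that
\begin{equation}\label{eq:incr}
\|\psi'-\psi\|_{C^m}\le r^{K/3}\quad(m\le K/4),\qquad \|\psi'\|_{C^m}\le Cs^{-m}\quad(\text{all }m).
\end{equation}
Moreover, $(\phi',\psi')$ satisfies \textup{(A2)--(A4)} in $B_{R-3\lambda}$, both for the parameters $(K,r')$ and for $(K+1,r')$.
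\end{proposition}

\begin{proof}
The proof has four steps.

\textit{Step 1. The correction.} By \eqref{eq:phases}, $\phi$ is harmonic and bounded within distance $cs$ of $B_{R-\lambda/2}\cap\{z=s\}$. On this surface, therefore, $|\phi-\tilde\psi|\le C\eps$ and $|D^m(\phi-\tilde\psi)|\le Cs^{-m}$. Let $h$ be the restriction of $\phi-\tilde\psi$ to $\{z=s\}$, multiplied by the cut-off function used for $f$ and $g$. By the interpolation in Lemma \ref{lem:data}, $h$ satisfies the hypothesis of Lemma \ref{lem:lin+}. Let $\zeta$ be the resulting solution, extended to $\R^n$, and set $\psi'=\tilde\psi+\zeta$. Then
\begin{equation}\label{eq:top}
\psi'=\phi\qquad\text{on }B_{R-\lambda}\cap\{z=s\}.
\end{equation}
The bounds \eqref{eq:incr} follow from \eqref{eq:arith}, \eqref{eq:smooth} and \eqref{eq:zeta}. They imply (A2) for both new sets of parameters, because $r'/s\to0$. Since $|W_{\psi'}-W|\le C\beta$, Lemma \ref{lem:quad} and \eqref{eq:bulk} show that the new residuals are at most $C\beta^2$. By \eqref{eq:arith} this gives (A3).

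\textit{Step 2. The barrier.} Put $R_1=R-2\lambda$, $\Omega=B_{R_1}\cap\{|z|<s\}$ and $\eps_1=\eps s^{-n-2}$. By (A4), \eqref{eq:smooth} and \eqref{eq:zeta},
\begin{equation}\label{eq:crude}
|\phi-\psi'|<\eps_1\qquad\text{in }\overline\Omega .
\end{equation}
Define
\[
H=\frac{\beta^2}{\eps_1}+\exp\bigl(s^{-1/3}(|x|^2-R_1^2)\bigr),\qquad b_1=H\Bigl(3-\frac zs-\frac{z^2}{s^2}\Bigr),\qquad b_2=\Bigl(\frac{z_-}s\Bigr)^{8K},
\]
and $b=\eps_1(b_1+b_2)$. Note that $\beta^2\le\eps_1$, that $H\le b_1\le4H$ for $|z|\le s$, and that $|D^mH|\le Cs^{-m/3}H$. Within distance $s^2$ of $\overline\Omega$, the $C^3$ norm of $b$ is at most $C\eps_1s^{-3}\le\beta$. Using $X\cdot\nabla z=0$ we compute
\begin{align*}
\Delta b_1&=H\bigl(-2|\nabla W|^2s^{-2}+O(s^{-4/3})\bigr)\le-cHs^{-2}&&\text{for }|z|\le s,\\
\cB b_1&=H\bigl(-|\nabla W|^2s^{-1}+O(s^{-2/3})\bigr)\le-cHs^{-1}&&\text{for }z=0 .
\end{align*}
Furthermore $\cB b_2=0$ for $z=0$, and $|\Delta b_2|\le Cs^{-2}(\beta/s)^{8K-2}\le\beta^2$ for $z\ge-C\beta$. Since $\eps_1H\ge\beta^2$, we obtain
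\begin{equation}\label{eq:barrier}
\Delta b\le-c\beta^2s^{-2}\quad\text{for }-C\beta\le z\le s,\qquad \cB b\le-c\beta^2s^{-1}\quad\text{for }z=0 .
\end{equation}

\textit{Step 3. Comparison.} Let $\chi^\pm=\psi'\pm b$. Then $\nabla W_{\chi^\pm}\ne0$ in $\Omega$, and $\{W_{\chi^\pm}\ge0\}\cap\Omega\subset\{z\ge-C\beta\}$. By \eqref{eq:bulk} and \eqref{eq:barrier},
\[
\pm\Delta\chi^\pm\le C\beta^2-c\beta^2s^{-2}<0\qquad\text{on }\Omega\cap\{W_{\chi^\pm}\ge0\}.
\]
Lemma \ref{lem:quad} with $\xi=\zeta\pm b$ gives
\[
\pm E_{\chi^\pm}\le C\beta^2-c\beta^2s^{-1}<0\qquad\text{on }\Omega\cap\{W_{\chi^\pm}=0\}.
\]
We also have $\chi^-<\phi<\chi^+$ on $\partial\Omega$. On $\{z=s\}$ this follows from \eqref{eq:top}. On $\{|x|=R_1\}$ and on $\{z=-s\}$ it follows from \eqref{eq:crude}, since $b\ge\eps_1$ there. Let
\[
\phi'=\max\{\chi^-,\min\{\phi,\chi^+\}\}\ \text{ in }\Omega,\qquad \phi'=\phi\ \text{ elsewhere}.
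\]
By two applications of Lemma \ref{lem:comp}, $\phi'$ is equivalent to $\phi$. By construction $|\phi'-\psi'|\le b$ in $\Omega$.

\textit{Step 4. The new layer.} In $B_{R-3\lambda}\cap\{|W_{\psi'}|<r'\}$ we have $|z|\le2r'$ and $R_1^2-|x|^2\ge\lambda^2=s^{1/4}$. In this set, therefore,
\[
b\le4\beta^2+4\eps_1\exp(-s^{-1/12})+\eps_1(2r^{1/4})^{8K}\le C\beta^2\le(r')^{K+1}.
\]
This is (A4), and the proposition is proved.
\end{proof}

\subsection{Proof of the regularity theorems}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
Take $N=N_{K_0}$ and $A=8K_0$.

\textit{Step 1. Iteration.} Put $\psi_0=\psi_*=\psi$, $r_0=\rho^8$, $R_0=\rho$ and
\[
\phi_0=\max\{\psi-\rho^A,\min\{\phi,\psi+\rho^A\}\}.
\]
By \eqref{eq:flat}, $\phi_0$ differs from $\phi$ only on an open set where $\theta=0$ a.e.\ and $|\nabla\psi|\le1$. So $\phi_0$ is equivalent to $\phi$, and $(\phi_0,\psi_0)$ is $(K_0,r_0)$-flat in $B_\rho$.

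Let $r_{j+1}=r_j^{3/2}$ and $R_{j+1}=R_j-3r_j^{5/32}$. Let $K_{j+1}=K_j+1$ if $r_{j+1}\le\bar r(K_j+1)$, and $K_{j+1}=K_j$ otherwise. If $\rho$ is small, then
\[
r_j\le\bar r(K_j),\qquad K_j\to\infty,\qquad R_j\ge3\rho/4,\qquad \sum_jr_j^{K_0/3}\le\min\{\tau,\rho^2\}.
\]
The last inequality and \eqref{eq:incr} preserve (A1). Proposition \ref{prop:step} thus gives pairs $(\phi_j,\psi_j)$ which are $(K_j,r_j)$-flat in $B_{R_j}$, with $\phi_j$ equivalent to $\phi$. By \eqref{eq:incr} and $K_j\to\infty$, the functions $\psi_j$ converge in every $C^m$ to some $\psi_\infty$. The sequences $r_j$ and $K_j$ depend only on $n,\Lambda,\rho$, so $\psi_\infty$ satisfies the stated bounds. Moreover,
\begin{equation}\label{eq:Wconv}
|W_{\psi_\infty}-W_{\psi_j}|\le Cr_j^{K_0/3}\le r_j^3 .
\end{equation}

\textit{Step 2. Identification of the limit.} Let $x\in B_{2\rho/3}$ and $W_{\psi_\infty}(x)\ne0$. If $|W_{\psi_\infty}(x)|\ge r_0/3$, we apply Lemma \ref{lem:phase} to $(\phi_0,\psi_0)$ with $\delta=r_0^2$. Otherwise $r_{j+1}/3\le|W_{\psi_\infty}(x)|<r_j/3$ for some $j$, and by \eqref{eq:Wconv} we can apply \eqref{eq:phases} to $(\phi_j,\psi_j)$. It follows that $\theta=\one_D$ in $B_{2\rho/3}$, where $D=\{W_{\psi_\infty}>0\}$, and that $|\nabla\phi|>1$ in $D$.

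The boundary $\Gamma$ of $D$ is smooth, because $\nabla W_{\psi_\infty}\ne0$. By \eqref{eq:weak}, $\phi$ solves the homogeneous Neumann problem in $D$, so it is smooth up to $\Gamma$. All $\phi_j$ agree with $\phi$ on $\overline D$. Hence (A4) and \eqref{eq:Wconv} give $\phi=\psi_\infty$ on $\Gamma$. By (A3), $E_{\psi_\infty}=0$ on $\Gamma$. Thus $\nabla\phi$ and $\nabla\psi_\infty$ are both tangent to $\Gamma$, and they coincide there. This yields $|\nabla\phi|=1$ and, by \eqref{eq:kappa}, $\kappa=|\nabla W_{\psi_\infty}|>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geo}]
Let $\Sigma$ be the graph of $g$, and normalize the potentials to have mean zero. Consider a sequence $(\phi_j,\theta_j)$ satisfying the hypotheses with $\eps_j\to0$. By \eqref{eq:holder}, a subsequence of $\phi_j$ converges locally uniformly, and weakly in $H^1$, to some $\phi$. Since $\theta_j\to\one_{\{x_n>g\}}$ a.e., the limit solves the homogeneous Neumann problem above $\Sigma$. It is therefore smooth up to $\Sigma$ from above, with bounds in $Q_{3/4}$ that depend only on $g$ and $M$.

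Above $\Sigma$ the convergence is locally smooth, so $|\nabla\phi|\ge1$ there. Below $\Sigma$ we have $|\nabla\phi|\le1$, so the tangential gradient of $\phi$ on $\Sigma$ has length at most $1$. With the Neumann condition this gives $|\nabla\phi|=1$ on $\Sigma$. By \eqref{eq:kappa}, $\kappa\ge c(g)>0$.

Hence $\phi$, restricted to $Q_{3/4}\cap\{x_n\ge g\}$, has an extension $\psi$ to which Theorem \ref{thm:reg} applies around every point of $\Sigma\cap\overline Q_{1/2}$. The constants $\Lambda$ and $\rho$ can be chosen in terms of $g$ and $M$ only. For large $j$ we have $|\phi_j-\psi|\le\rho^A$ in $Q_{3/4}\cap\{x_n\ge g-\eps_j\}$, which implies \eqref{eq:flat}. As the sequence was arbitrary, every weak solution with small enough $\eps$ satisfies \eqref{eq:flat} for some such $\psi$. The balls of radius $\rho/2$ cover the strip $Q_{1/2}\cap\{|x_n-g|\le\eps\}$. In each of them $\partial_nW_{\psi_\infty}\ge c$, so the free boundary is a graph with the stated bounds.
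\end{proof}

\section{Irregularity of flat cavity flows}\label{sec:irr}

In this section $\sigma=-1$ and $n\ge3$.

\subsection{Local solvability of the linear problem}

\begin{lemma}\label{lem:lin-}
There is $d>0$, depending only on $n,\Lambda,k,K$, such that \eqref{eq:lin} has a solution in the coordinate cube which satisfies \eqref{eq:zeta}.
\end{lemma}

\begin{proof}
Let $\gamma$ be large and $d=\gamma^{-2}$. We work with functions of the form $e^{\gamma t}$ times a function periodic in $x'$. We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the $L^2$ product and norm with weight $e^{-2\gamma t}$ over one period of the layer $\{0<z<d\}$. The index $0$ indicates the same quantities on $\{z=0\}$. In this class $\gamma\|F\|\le\|F_t\|$. Since $\gamma d$ is small, Poincar\'e's inequality shows that the Dirichlet problem for $\dv(a\nabla\,\cdot)$ is uniquely solvable in this class. Until $\gamma$ is fixed, the constants do not depend on it.

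\textit{Step 1. The basic estimate.} Let $\zeta,F,G$ be smooth. Suppose that $\dv(a\nabla\zeta-F)=0$, that $\zeta=0$ on $\{z=d\}$, and that $\langle\mathcal R,\zeta_t\rangle_0=0$, where
\[
\mathcal R:=\partial_t(J\zeta_t)-e_n\cdot(a\nabla\zeta-F)-G .
\]
We claim that $\cE(\zeta):=\|\nabla\zeta\|+\|\zeta_t\|_0$ satisfies
\begin{equation}\label{eq:energy}
\gamma\,\cE(\zeta)\le C\bigl(\|F_t\|+\|G\|_0\bigr).
\end{equation}
Multiply the equation by $e^{-2\gamma t}\zeta_t$ and integrate by parts. This gives
\begin{multline}\label{eq:ident}
\gamma\langle J\zeta_t,\zeta_t\rangle_0+\gamma\langle a\nabla\zeta,\nabla\zeta\rangle
=-\tfrac12\langle J_t\zeta_t,\zeta_t\rangle_0+\tfrac12\langle a_t\nabla\zeta,\nabla\zeta\rangle\\
+2\gamma\langle e_1\cdot(a\nabla\zeta-F),\zeta_t\rangle+\langle2\gamma F-F_t,\nabla\zeta\rangle+\langle G,\zeta_t\rangle_0 .
\end{multline}
The only term on the right which may be comparable to the left side is $2\gamma\langle e_1\cdot a\nabla\zeta,\zeta_t\rangle$. We estimate $\|\zeta_t\|$ by duality. Let $V$ be $e^{-\gamma t}$ times a periodic function, with $\dv(a\nabla V)=e^{-2\gamma t}\zeta_t$ and $V=0$ on both faces of the layer. Apply the $H^2$ estimate and the trace inequality in the layer rescaled to unit thickness. They show that, with the weight $e^{2\gamma t}$, the norm of $\nabla V$ is at most $Cd\|\zeta_t\|$ in the layer and at most $C\sqrt d\|\zeta_t\|$ on $\{z=0\}$. Since $\dv(a\nabla\zeta_t)=\dv(F_t-a_t\nabla\zeta)$, Green's formula yields
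\[
\|\zeta_t\|\le C\sqrt d\,\|\zeta_t\|_0+Cd\bigl(\|F_t\|+\|\nabla\zeta\|\bigr)\le C\gamma^{-1}\bigl(\cE(\zeta)+\|F_t\|\bigr).
\]
Thus \eqref{eq:ident} implies $c\gamma\cE^2\le C\cE^2+C(\|F_t\|+\|G\|_0)\cE$, and \eqref{eq:energy} follows for large $\gamma$.

\textit{Step 2. Galerkin approximation.} Extend $f$ and $g$ from the cube so that they belong to our class. Take $F=e_n\int_0^zf$ and $G=g$. Then \eqref{eq:lin} means that $\dv(a\nabla\zeta-F)=0$ and $\mathcal R=0$. Fix $L\in\mathbb N$. We solve the interior equation exactly, with $\zeta=0$ on $\{z=d\}$ and with $e^{-\gamma t}\zeta|_{z=0}$ a trigonometric polynomial of degree at most $L$. We require that $e^{-\gamma t}\mathcal R$ have no Fourier modes of degree at most $L$. This is a square linear system, and it is uniquely solvable by \eqref{eq:energy}.

For a derivative $\partial^\alpha$ in $x'$, the function $\partial^\alpha\zeta$ satisfies the hypotheses of Step 1 with
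\[
F^\alpha=\partial^\alpha F-[\partial^\alpha,a]\nabla\zeta,\qquad G^\alpha=\partial^\alpha G-\partial_t\bigl([\partial^\alpha,J]\zeta_t\bigr).
\]
Put $M=N_K+n$ and $\cE_M=\sum_{|\alpha|\le M}s^{|\alpha|}\cE(\partial^\alpha\zeta)$. The commutators contribute to $F^\alpha_t$ and $G^\alpha$ products of two factors. One factor is a derivative of $a$ or $J$ of order $j\ge1$, which is $O(s^{1-j})$ by \eqref{eq:coef}. The other is $\nabla\partial^{\alpha'}\zeta$ or $\partial^{\alpha'}\zeta_t$, with $|\alpha'|=|\alpha|+1-j$. Hence \eqref{eq:energy} and Lemma \ref{lem:data} give
\[
\gamma\,\cE_M\le C\cE_M+C(\gamma)\,\eps s^{-2}.
\]
We now fix $\gamma\ge2C$. Then $\cE_M\le C\eps s^{-2}$, uniformly in $L$. Using the equation for the derivatives in $z$, we get $\|D^m\zeta\|\le C\eps s^{-m-2}$ for $m\le M$. A weak limit as $L\to\infty$ solves \eqref{eq:lin}. Sobolev's inequality on cubes of side $s$ costs a factor $s^{-n/2}$ and gives \eqref{eq:zeta}.
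\end{proof}

\subsection{Short waves}

Let $x_0=\Theta(0)$. This is the point of $\{W=0\}$ on the $x_n$-axis. We detect irregularity with the finite difference
\[
\ell(v):=\sum_{j=0}^{2K}(-1)^j\binom{2K}{j}\,v\bigl(x_0+(j+1)se_n\bigr).
\]

\begin{lemma}\label{lem:wave}
There is $k_1(n)$ such that, if $k\ge k_1$, there is a real $w\in C_c^\infty(\R^n)$ with $|\ell(w)|\ge c$, with $|D^mw|\le Cs^{-m}$ for all $m$, and with
\[
|\Delta w|\le Cs^{2n+3}\ \text{ in }B_R\cap\{z\ge-s\},\qquad |\cB w|\le Cs^{2n+3}\ \text{ on }B_R\cap\{z=0\}.
\]
\end{lemma}

\begin{proof}
The index $2$ refers to the variable $y_1$, which exists because $n\ge3$. Evaluating the coefficients at $z=0$, put
\[
q=\sqrt{a^{nn}a^{22}-(a^{2n})^2},\qquad p=\frac{q+ia^{2n}}{a^{nn}},\qquad T(t,y)=\int_0^t\sqrt{q/J}.
\]
Then $\operatorname{Re}p\ge c$ and $T_t\ge c$. We use the ansatz
\[
w_0=e^{i\Phi}U(x',Z),\qquad \Phi=\frac{y_1}s+\frac T{\sqrt s},\qquad Z=\frac zs .
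\]
Expanding $a$ in powers of $z=sZ$, we can write
\[
s^2e^{-i\Phi}J\Delta w_0\sim\sum_{l\ge0}s^{l/2}L_lU,\qquad s\,e^{-i\Phi}J\cB w_0\big|_{z=0}=(M_0+s^{1/2}M_1+sM_2)U\big|_{Z=0}.
\]
The $L_l$ are differential operators whose coefficients are polynomials in $Z$, and $L_1$ contains no derivatives in $x'$. Let $U=e^{-pZ}P$, where $P$ is a polynomial in $Z$. The choices of $p$ and $T$ give
\[
L_0U=e^{-pZ}(a^{nn}P_{ZZ}-2qP_Z),
\]
and, at $Z=0$, with a coefficient $c_0=c_0(x')$,
\[
M_0U=-a^{nn}P_Z,\qquad M_1U=2iJT_tP_t+c_0P .
\]
The map $P\mapsto a^{nn}P_{ZZ}-2qP_Z$ is onto the polynomials, and its kernel consists of the constants.

Take $U=\sum_{j=0}^{4n+10}s^{j/2}e^{-pZ}P_j$, and write $A_j=P_j|_{Z=0}$. The equations of order zero hold if $P_0=A_0$. For $j\ge1$, the interior equation of order $s^{j/2}$ determines $P_j-A_j$ from $P_0,\dots,P_{j-1}$. The result depends on $A_{j-1}$ linearly and without derivatives. The boundary equation of the same order is therefore a linear ordinary differential equation in $t$ for $A_{j-1}$, with leading coefficient $2iJT_t\ne0$. We solve these equations successively, with $A_0=1$ and $A_j=0$ for $j\ge1$ on $\{t=0\}$, and we set the last $A_j$ equal to zero.

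The construction differentiates $a$ and $J$ a number of times that depends only on $n$. If $k$ is large, then by \eqref{eq:coef} the coefficients of all remainders are bounded. Moreover, $T$, $p$ and the coefficients of the $P_j$ are bounded in $C^1$, and their derivatives of order $m\ge1$ are $O(s^{1-m})$. Since $Z^le^{-pZ}$ is bounded for $Z\ge-2$, the function $w_0$ satisfies the asserted upper bounds. We cut it off in $\{-2s<z<-s\}$ and near the boundary of the cube.

The $x_n$-axis is the line $x'=0$, on which $\Phi=0$. Hence $w_0(x_0+jse_n)=\mu^j+O(\sqrt s)$ for $j\le2K+1$, where $c\le|\mu|\le1-c$. It follows that $\ell(w_0)=\mu(1-\mu)^{2K}+O(\sqrt s)$. So either the real or the imaginary part of $w_0$ has all the required properties.
\end{proof}

\subsection{Proof of the irregularity theorem}

\begin{proof}[Proof of Theorem \ref{thm:irr}\textup{(i)}]
We may assume $k\ge\max\{4,k_1\}$. Let $\psi_*$ be the given solution, fix $K=\max\{K_0,4k\}$, and let $d$ be as in Lemma \ref{lem:lin-}. Choose $\rho\le\rho_1/2$ such that $\psi_*$ is a solution in $B_{2\rho}$ and $|W_{\psi_*}|<d/2$ there. For every small $r_0$, the function $\psi_0=\psi_*$ is a $(K,r_0)$-approximate solution in $B_{2\rho}$.

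\textit{Step 1. Iteration.} Let $\psi$ be a $(K,r)$-approximate solution in $B_R\subset B_{2\rho}$, so close to $\psi_*$ that $B_R\subset\{z<d\}$. Let $\zeta$ and $w$ be given by Lemmas \ref{lem:lin-} and \ref{lem:wave}. Put
\[
\psi'=\tilde\psi+\zeta\pm\delta w,\qquad \delta=(r')^Ks^{-2n-2}\le\eps,
\]
and choose the sign so that $|\ell(\psi')|\ge\delta|\ell(w)|\ge c\delta$. Then
\begin{equation}\label{eq:incr2}
\|\psi'-\psi\|_{C^m}\le C\eps s^{-m-n-1}\quad(m\le N_K),\qquad \|\psi'\|_{C^{N_K}}\le Cs^{-N_K}\le(r')^{-N_K}.
\end{equation}
By Lemma \ref{lem:quad}, \eqref{eq:bulk} and Lemma \ref{lem:wave}, the residuals of $\psi'$ in $B_{R-3\lambda}$ are at most
\[
C\beta^2+C\delta s^{2n+3}\le(r')^K .
\]
By \eqref{eq:arith} and \eqref{eq:incr2}, $\|\psi'-\psi\|_{C^k}\le r^{K/3}$. If $r_0$ is small, the construction can therefore be repeated indefinitely, with $r_{j+1}=r_j^{3/2}$ and radii larger than $\rho$. The functions $\psi_j$ converge in $C^k$ to some $\phi$, and $\|\phi-\psi_*\|_{C^k}\le2r_0^{K/3}$ is as small as we wish. By (A3), $\phi$ solves \eqref{eq:NB} in $B_\rho$ with $D=\{W_\phi<0\}$.

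\textit{Step 2. The limit is not smooth.} Let $s_j,\delta_j,\ell_j$ be the objects used in passing from $\psi_j$ to $\psi_{j+1}$. Since $s_{j+1}=s_j^{3/2}$, \eqref{eq:incr2} gives
\[
\|\phi-\psi_{j+1}\|_{C^0}\le Cr_{j+1}^Ks_{j+1}^{-n-1}=C\delta_js_j^{(n+1)/2}=o(\delta_j).
\]
Hence $|\ell_j(\phi)|\ge c\delta_j\ge cs_j^{6K/5}$ for large $j$. The free boundary moves by $o(s_j)$ from step $j$ on. So the segment on which $\ell_j$ samples $\phi$ lies in $D$, and it converges to the point $x_\infty\in B_\rho$ where $\Gamma$ meets the $x_n$-axis.

If $\Gamma$ were of class $C^{2K+1}$ near $x_\infty$, Schauder theory for the Neumann problem would show that $\phi$ is $C^{2K}$ up to the boundary near this point. Then $|\ell_j(\phi)|\le Cs_j^{2K}$, a contradiction. The theorem holds with $k'=2K+1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:irr}\textup{(ii)}]
We construct short Kelvin waves \cite{Kel} on a hollow vortex by the method of Crandall and Rabinowitz \cite{CR}, uniformly in the wavelength. The notation of this proof is independent of \eqref{eq:par}. Put $x_1=\lambda\xi$ and $\varrho=1+\lambda z$, and let
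\[
\Psi=\vartheta+\lambda^{3/2}b\,\bigl(\xi+v(\xi,z)\bigr)\qquad\text{for }z>\eta(\xi).
\]
Here $b$ is a constant close to $1$. The functions $\eta$ and $v$ are $2\pi$-periodic in $\xi$, with $\eta$ even and of mean zero, and $v$ odd. The function $\Psi$ is harmonic and satisfies the Neumann condition if
\begin{equation}\label{eq:cell}
v_{\xi\xi}+v_{zz}+\frac{\lambda v_z}{1+\lambda z}=0\ \text{ for }z>\eta,\qquad v_z=\eta'(1+v_\xi)\ \text{ for }z=\eta .
\end{equation}
Its speed is constant on the boundary if
\[
\mathcal F_\lambda(\eta,b):=\Pi\Bigl[\frac{b^2}2\bigl(2v_\xi+|\nabla v|^2\bigr)\big|_{z=\eta}-\frac{\eta+\lambda\eta^2/2}{(1+\lambda\eta)^2}\Bigr]=0,
\]
where $\Pi$ subtracts the mean.

In $\{z>1\}$ the decaying solutions of the first equation are series in $\mathrm K_0(j\varrho/\lambda)\sin j\xi$, where $\mathrm K_0$ and $\mathrm K_1$ denote the modified Bessel functions. So it suffices to solve \eqref{eq:cell} in $\{\eta<z<1\}$, with $v_z+\mathcal N_\lambda v=0$ on $\{z=1\}$. The operator $\mathcal N_\lambda$ multiplies the $j$-th mode by
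\[
j\,\frac{\mathrm K_1}{\mathrm K_0}\Bigl(\frac{j(1+\lambda)}\lambda\Bigr)=j+O(\lambda),
\]
uniformly in $j\ge1$. Since $C^{2,1/2}\subset H^2\subset C^{1,1/2}$ on the circle, $\mathcal N_\lambda\to|D|$ in the norm of operators from $C^{2,1/2}$ to $C^{1,1/2}$.

For $\eta=0$ and $\lambda=0$, this boundary value problem is an isomorphism on odd functions in H\"older spaces. After flattening the boundary, we obtain for small $\lambda\geq0$ and small $\eta\in C^{2,1/2}$ a solution with $\|v\|_{C^{2,1/2}}\le C\|\eta\|_{C^{2,1/2}}$. The map $\mathcal F_\lambda$, with values in $C^{1,1/2}$, is smooth in $(\eta,b)$. It converges with its derivatives to $\mathcal F_0$ as $\lambda\to0$, and
\[
\mathcal F_\lambda(0,b)=0,\qquad D_\eta\mathcal F_0(0,b)=b^2|D|-1 .
\]
Write $\eta=\alpha(\cos\xi+e)$, where $e$ contains only modes $j\ge2$. The map $\alpha^{-1}\mathcal F_\lambda(\eta,b)$ extends smoothly to $\alpha=0$. For $\alpha=\lambda=0$ it vanishes at $(e,b)=(0,1)$, and its derivative there is the isomorphism
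\[
(\dot e,\dot b)\mapsto(|D|-1)\dot e+2\dot b\cos\xi .
\]
The contraction principle gives a solution $(e,b)$ close to $(0,1)$ for all small $\alpha$ and $\lambda$. We fix a small $\alpha>0$. Then $|\eta|\le1$ and $\max|\eta'|\ge\alpha/2$.

Let $q=1+O(\lambda)$ be the boundary speed, and put $\phi_\lambda=\Psi/q$. The gradient of $v$ is bounded and tends to zero as $z\to\infty$. Hence $|\nabla\phi_\lambda-\nabla\vartheta|\le C\sqrt\lambda$. The function $|\nabla\Psi|^2$ is subharmonic and periodic, and it tends to $\lambda b^2<q^2$ at infinity. So $|\nabla\phi_\lambda|\le1$. Finally, $q^2\nabla W_{\phi_\lambda}=-\varrho^{-3}\nabla\varrho+O(\alpha)$ on the boundary, which gives $\kappa=-1+O(\alpha+\lambda)\le-1/2$.
\end{proof}

\section{Existence of knotted free boundaries}\label{sec:knot}

\begin{proof}[Proof of Theorem \ref{thm:knot}]
Dilate by $1/\delta$. A smooth orthonormal normal frame along the curve gives coordinates $(t,\varrho,\vartheta)$ on $\Omega=\{1/2<\varrho<2\}$. In these coordinates the Euclidean metric differs from $dt^2+d\varrho^2+\varrho^2d\vartheta^2$ by $O(\delta)$, together with all derivatives. The volume of $\Omega$ is $O(1/\delta)$. Let $u_0=\nabla\vartheta$ and $\theta_0=\one_{\{\varrho<1\}}$.

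\textit{Step 1. A weak solution.} The functional $\int_\Omega(|u_0+\nabla f|^2-1)_+$ is convex and continuous on $H^1(\Omega)$, and it is coercive modulo constants. Let $f$ be a minimizer and $u=u_0+\nabla f$. By the subdifferential calculus for integral functionals \cite{ET}, there is $\theta$ such that $(u,\theta)$ obeys the constraints in \eqref{eq:weak} and
\begin{equation}\label{eq:EL}
\int_\Omega\theta u\cdot\nabla\eta=0\qquad\text{for all }\eta\in H^1(\Omega).
\end{equation}
In the product metric $\int\theta_0u_0\cdot\nabla f$ vanishes, so in the Euclidean metric it is bounded by $C\delta\int\theta_0|\nabla f|$.

Apply \eqref{eq:mono} to $(u,\theta)$ and $(u_0,\theta_0)$. Its last term is nonnegative outside a layer $\{|\varrho-1|\le C\delta\}$. In this layer, which has bounded volume, it is at least $-C\delta$. Taking $\eta=f$ in \eqref{eq:EL} and using Young's inequality, we obtain
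\begin{equation}\label{eq:small}
\int_\Omega(\theta+\theta_0)|\nabla f|^2\le C\delta .
\end{equation}

\textit{Step 2. Flatness.} Where $\theta<1$ we have $|u|\le1$. So by \eqref{eq:small}, $\nabla f$ is bounded in $L^2$ on pieces of $\Omega$ of unit length. By \eqref{eq:holder}, $f$ is uniformly H\"older continuous on $\{0.6\le\varrho\le1.9\}$. Let $g(t)$ be the average of $f$ against a fixed smooth weight, independent of $\vartheta$ and supported in $\{|t'-t|<1,\ 0.7<\varrho<0.9\}$. Then $|g'|+|g''|\le C\sqrt\delta$. Poincar\'e's inequality, \eqref{eq:small} and the H\"older bound give numbers $\eps_\delta\to0$ with
\[
|f-g|\le\eps_\delta\qquad\text{on }\{0.6\le\varrho\le1+\delta^{1/4}\}.
\]
For $\varrho\ge1+\delta^{1/4}$ we have $|u_0+\nabla g|<1$. Hence $u\cdot\nabla(f-g)>0$ at points of this region where $\theta>0$. Testing \eqref{eq:EL} with $(\pm(f-g)-\eps_\delta)_+\one_{\{\varrho>1\}}$ shows that $\theta=0$ a.e.\ in $\{\varrho>1,\ |f-g|>\eps_\delta\}$. We may therefore truncate $f$ in $\{\varrho>1\}$ and pass to an equivalent potential with $|f-g|\le\eps_\delta$ on $\{\varrho\ge0.6\}$.

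\textit{Step 3. Regularity.} Consider a ball of fixed small radius centered on $\{\varrho=1\}$. Up to a constant, $\vartheta+f$ differs there by $o(1)$ from the angle function of a straight line, uniformly in the center. This angle function is a solution of sign $1$. By Theorem \ref{thm:reg}, the free boundary near $\{\varrho=1\}$ is a smooth normal graph $\Gamma$, on which $u\cdot\nu=0$ and $|u|=1$. Lemma \ref{lem:phase}, applied with $\psi=\vartheta+g$, shows that
\[
\theta=1\ \text{ and }\ |u|>1\quad\text{for }0.65\le\varrho\le1-o(1),\qquad \theta=0\quad\text{for }1+o(1)\le\varrho\le1.9 .
\]
In particular, the height of $\Gamma$ is $o(1)$.

It remains to consider $\Omega'=\{1/2<\varrho<0.7\}$. Let $\tilde f$ solve $\dv(u_0+\nabla\tilde f)=0$ in $\Omega'$, with $\tilde f=f$ on $\{\varrho=0.7\}$ and with $u_0+\nabla\tilde f$ tangent to $\{\varrho=1/2\}$. Testing with $\tilde f-f$ as in Step 1 gives $\|\nabla\tilde f\|_{L^2}\le C\sqrt\delta$. Near $\{\varrho=0.7\}$ we have $\Delta f=-\dv u_0=O(\delta)$, so $\nabla f$ is $O(\sqrt\delta)$ in $C^2$ there. Local elliptic estimates now give $|\nabla\tilde f|\le C\sqrt\delta$, and hence $|u_0+\nabla\tilde f|>1$ in $\Omega'$.

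Test both equations with $f-\tilde f$, extended by zero, and use \eqref{eq:mono} with $\theta'=1$. It follows that $f=\tilde f$ in $\Omega'$. Thus $u$ is smooth up to the wire and tangent to it, and $\theta=1$ and $|u|>1$ in all of $D$. Scaling back completes the proof.
\end{proof}

\end{document}
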